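\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\val}{val}

\title{Asymptotically tight hardness for packing and coloring boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
The maximum number of pairwise disjoint members in a family of $n$ axis-parallel boxes in $\mathbb{R}^d$ can be approximated in polynomial time within a factor of $O_d((\log n)^{d-2})$. It is a long-standing problem to find the best possible ratio. We prove that for every sufficiently large fixed $d$, no polynomial time algorithm achieves the ratio
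$$(\log n)^{d\left(1-\frac{7\log\log d}{\log d}\right)},$$
unless NP has randomized quasi-polynomial time algorithms. Under this assumption, the optimal exponent of $\log n$ is therefore $(1-o(1))d$ as $d\to\infty$.

The same construction determines the exponent for the chromatic number asymptotically. For every $\varepsilon>0$ and sufficiently large $d$, it is hard to tell families that can be colored with $(\log n)^{\varepsilon d}$ colors from families in which at most $n(\log n)^{-(1-\varepsilon)d}$ boxes are pairwise disjoint.
\end{abstract}

\section{Introduction}

Selecting many pairwise disjoint members of a family of boxes, and splitting the family into few such subfamilies, are two basic optimization problems of computational geometry. Both are easy for intervals. In higher dimensions, the known algorithms remove the dimensions one at a time, and pay a factor of about $\log n$ for each. It has been unclear how much of this loss is necessary. We show that almost all of it is: out of $d$ logarithmic factors, an efficient algorithm can save only $o(d)$.

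Boxes are always axis-parallel, $\log$ is the base 2 logarithm, and constants in the $O(.)$ notation may depend on $d$, which is fixed. We call a problem \emph{quasi-NP-hard} if a randomized quasi-polynomial time algorithm for it would give such an algorithm for every problem in NP. Here, quasi-polynomial time means $2^{(\log n)^{O(1)}}$ on inputs of length $n$, and two-sided bounded error is allowed.

\subsection{Independence number}

The \emph{independence number} $\alpha(\B)$ of a family of boxes $\B$ is the largest number of pairwise disjoint members of $\B$. Computing it is NP-hard already in the plane \cite{FPT81,IA83}, but the planar problem has good approximation algorithms. The ratio $O(\log n)$ of Agarwal, van Kreveld, and Suri \cite{AKS98} was improved to $O(\log\log n)$ by Chalermsook and Chuzhoy \cite{CC09}, and to a constant by Mitchell \cite{M21}; see \cite{GRR26,GKMMPW21} for the ratio $2+\varepsilon$. In quasi-polynomial time, Adamaszek and Wiese \cite{AW13} even achieve $1+\varepsilon$.

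Much less is known for $d\geq 3$. Divide and conquer gives the ratio $O((\log n)^{d-1})$, see e.g.\ \cite{BDMR01}, and this becomes $O((\log n)^{d-2})$ if Mitchell's algorithm is used as the base case. We recall the argument in Section \ref{section:upper}. Chleb\'ik and Chleb\'ikov\'a \cite{CC07} highlighted the problem of how closely $\alpha(\B)$ can be approximated, and proved that beating $245/244$ is NP-hard for every $d\geq 3$. To our knowledge, no published hardness factor in fixed dimension grows with $n$. A construction of Tomon \cite{T23} shows that the natural linear programming relaxation has integrality gap $\Omega((\log n/\log\log n)^{d-2})$, but this does not restrict other algorithms. Our first result does, with an exponent that matches the upper bound asymptotically.

\begin{theorem}\label{thm:independence}
For every sufficiently large $d$, it is quasi-NP-hard to approximate the independence number of a family of $n$ boxes in $\mathbb{R}^d$ within a factor of
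$$(\log n)^{d\left(1-\frac{7\log\log d}{\log d}\right)}.$$
\end{theorem}

\subsection{Chromatic number}

The \emph{chromatic number} $\chi(\B)$ is the least number of colors needed to color $\B$ so that intersecting boxes get different colors. Chalermsook and Walczak \cite{CW21} color rectangles of clique number $\omega$ with $O(\omega\log\omega)$ colors in polynomial time. From dimension 3 on, the clique number is a poor guide: Burling \cite{B65} found triangle-free families of unbounded chromatic number, and Tomon \cite{T26} recently raised their chromatic number to $(\log n)^{1-o(1)}$. In general, divide and conquer approximates $\chi(\B)$ within a factor of $O((\log n)^{d-1})$. This exponent is also asymptotically optimal. In fact, we prove the following analogue for boxes of a theorem of Feige and Kilian \cite{FK98} about general graphs.

\begin{theorem}\label{thm:coloring}
Let $\varepsilon\in(0,1/3)$, and let $d$ be sufficiently large with respect to $\varepsilon$. Given a family $\B$ of $n$ boxes in $\mathbb{R}^d$, it is quasi-NP-hard to distinguish between the cases
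$$\chi(\B)\leq (\log n)^{\varepsilon d}\qquad\text{and}\qquad \alpha(\B)\leq \frac{n}{(\log n)^{(1-\varepsilon)d}}.$$
In particular, it is quasi-NP-hard to approximate $\chi(\B)$ within a factor of $(\log n)^{(1-3\varepsilon)d}$.
\end{theorem}

\section{The main theorem}

Both results follow from a single reduction. For a graph $G$, write $\rho(G)=\alpha(G)/|V(G)|$, and for a family of boxes, write $\rho(\B)=\alpha(\B)/|\B|$. The reduction turns a graph of bounded degree into a family of boxes that behaves like its $r$-th power. The point is that $\log n$ is only about $d^{r/d}$.

\begin{theorem}\label{thm:main}
For every $d\geq 100$ there is a randomized quasi-polynomial time algorithm with the following property. Let $G$ be a graph of maximum degree at most $d/100$ on $M$ vertices, where $M$ is sufficiently large, and let $r=d\lceil\log\log M\rceil$. On input $G$, with probability at least $4/5$, the algorithm outputs a family $\B$ of $n$ boxes in $\mathbb{R}^d$ such that
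\begin{enumerate}
\item[(1)] $d^r\leq(\log n)^d\leq (6d)^r$,
\item[(2)] $(\rho(G)/3)^r\leq \rho(\B)\leq (15\rho(G)\log d)^r$,
\item[(3)] $\chi(\B)\leq\chi(G)^r$.
\end{enumerate}
\end{theorem}

We combine this with the following two known results.

\begin{theorem}[Chan \cite{C16}]\label{thm:chan}
There is a constant $C$ such that for every sufficiently large $\Delta$, the following problem is NP-hard under randomized reductions. Given $\beta>0$ and a graph $G$ of maximum degree at most $\Delta$, distinguish $\rho(G)\geq\beta$ from $\rho(G)\leq C\beta(\log\Delta)^4/\Delta$.
\end{theorem}

\begin{theorem}[Khot \cite{K01}, see also \cite{MS11}]\label{thm:khot}
For every sufficiently large $K$ there is a constant $D$ such that for graphs $G$ of maximum degree at most $D$, it is NP-hard to distinguish $\chi(G)\leq K$ from $\rho(G)\leq K^{-(\log K)/25}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:independence}]
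Apply Theorem \ref{thm:main} to an instance of Theorem \ref{thm:chan} with $\Delta=\lfloor d/100\rfloor$. By (2), we get a lower bound on $\alpha(\B)$ in the first case and an upper bound in the second. If $d$ is large, the ratio of these bounds is at least
$$\left(\frac{\Delta}{45C(\log d)^5}\right)^r>\left(\frac{d}{(\log d)^6}\right)^r.$$
On the other hand, for $\gamma=1-\frac{7\log\log d}{\log d}$, property (1) gives
$$(\log n)^{\gamma d}\leq(6d)^{\gamma r}\leq\left(\frac{6d}{(\log d)^7}\right)^r\leq\left(\frac{d}{(\log d)^6}\right)^r.$$
So a $(\log n)^{\gamma d}$-approximation of $\alpha(\B)$ tells the two cases apart. Finally, a running time that is quasi-polynomial in $n$ is also quasi-polynomial in $M$.
\end{proof}

For the chromatic number, we need a version of Theorem \ref{thm:khot} with a near-optimal dependence on the degree. It follows by two standard steps, taking a graph product \cite{FK98} and sampling edges \cite{AKS11}.

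\begin{lemma}\label{lemma:degree}
Let $\varepsilon>0$ and let $\Delta$ be sufficiently large. For graphs $G$ of maximum degree at most $\Delta$, it is NP-hard under randomized reductions to distinguish $\chi(G)\leq\Delta^{\varepsilon}$ from $\rho(G)\leq\Delta^{-(1-\varepsilon)}$.
\end{lemma}

\begin{proof}
Choose $K$ so large that $\delta=K^{-(\log K)/25}$ satisfies $K\leq(2\delta)^{-\varepsilon/2}$. Let $G_0$ be an instance of Theorem \ref{thm:khot} on $n_0$ vertices. We may assume that $n_0$ is large and that $G_0$ has an edge. For a large constant $t$, set
$$\gamma=2(2\delta)^t,\qquad \lambda=\left\lceil\frac{12Dt^3\ln(e/\gamma)}{\delta\gamma}\right\rceil,\qquad V=V(G_0)^t.$$
Place $\lambda|V|$ independent random edges on $V$, each generated as follows. Pick a uniform $i\in[t]$ and a uniform edge $uv$ of $G_0$, and join independent uniform elements $x,y\in V$ subject to $x_i=u$ and $y_i=v$. Then delete the vertices of degree more than $4\lambda$, and call the result $G$. At least half of the vertices remain. Coloring each coordinate separately shows that $\chi(G)\leq\chi(G_0)^t$.

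Suppose that $\rho(G_0)\leq\delta$, and let $S\subset V$ have size $\lceil\gamma|V|\rceil$. Let $Y_i$ be the set of $u\in V(G_0)$ such that $S$ contains at least a $\gamma/(2t)$ proportion of $\{x\in V:x_i=u\}$. At most $\gamma|V|/2$ elements of $S$ lie outside $Y_1\times\dots\times Y_t$, so $|Y_i|\geq(\gamma/2)^{1/t}n_0=2\delta n_0$ for some $i$. As $\alpha(G_0)\leq\delta n_0$, this $Y_i$ spans at least $\delta n_0$ of the at most $Dn_0$ edges of $G_0$. Hence, each random edge lies inside $S$ with probability at least $\delta\gamma^2/(4Dt^3)$, and $S$ receives no edge with probability at most $(e/\gamma)^{-3\gamma|V|}$. There are at most $(e/\gamma)^{2\gamma|V|}$ choices for $S$, so $\rho(G)\leq2\gamma$ with probability tending to 1 as $n_0\to\infty$.

Let $t$ be the largest integer for which $4\lambda\leq\Delta$. As $\Delta\to\infty$, both $\Delta$ and $1/(2\gamma)$ are of the form $(2\delta)^{-(1+o(1))t}$. Therefore, $K^t\leq\Delta^\varepsilon$ and $2\gamma\leq\Delta^{-(1-\varepsilon)}$ for large $\Delta$.
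\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coloring}]
Apply Theorem \ref{thm:main} to an instance of Lemma \ref{lemma:degree}, with $\Delta=\lfloor d/100\rfloor$ and with $\varepsilon/2$ in place of $\varepsilon$. In the first case, (1) and (3) give $\chi(\B)\leq d^{\varepsilon r}\leq(\log n)^{\varepsilon d}$. In the second case, for large $d$, (1) and (2) give
$$\rho(\B)\leq\left(15\Delta^{-(1-\varepsilon/2)}\log d\right)^r\leq(6d)^{-(1-\varepsilon)r}\leq(\log n)^{-(1-\varepsilon)d}.$$
The last statement follows from $\chi(\B)\geq1/\rho(\B)$.
\end{proof}

\section{The construction}

We now prove Theorem \ref{thm:main}, starting with an outline. Consider the axis-parallel lines of a $d$-dimensional grid. Lines of directions $i\neq j$ meet exactly when they lie in a common plane parallel to the $i$-th and $j$-th axes. Roughly, we write a random edge of the graph on every axis-parallel plane, and keep a line if the edges on its $d-1$ planes share a vertex. Disjoint families of such lines will correspond to independent sets of the graph, up to a factor of order $\log d$. We amplify this in $r$ rounds, each of which replaces the lines with thin copies of the whole configuration.

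A box is long or short in a given direction in each round, so a direct iteration needs $2^r$ scales on every axis, which is far too many. However, a typical box is long in a given direction in only $r/d$ rounds. Keeping only such boxes, we need only about $\binom{r}{r/d}\leq(ed)^{r/d}$ scales. This saving is the source of the exponent $(1-o(1))d$.

Our boxes are $s$-adic boxes of equal volume with a large base $s$, as in the construction of Tomon \cite{T23}. We also use an observation of Pach and Tardos recorded there: a disjoint subfamily chooses a side in each of a small number of complete bipartite graphs, which makes a union bound affordable. The sampling step in Lemma \ref{lemma:random} is familiar from the study of dense optimization problems \cite{GGR98}, and the replacement argument in Lemma \ref{lemma:round} is in the spirit of the densification method of Conlon, Fox, and Zhao \cite{CFZ15}.

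\medskip

Let $d,G,M,r$ be as in Theorem \ref{thm:main}, and set $c=\lceil\log d\rceil$. First, we assign directions to the vertices.

\begin{claim}\label{claim:partite}
In polynomial time and with probability at least $9/10$, we can construct a graph $H$ and a partition of $V(H)$ into independent sets $V_1,\dots,V_d$ of the same size $m\leq M$ such that
\begin{enumerate}
\item[(a)] every vertex has at most $c$ neighbors in each $V_j$,
\item[(b)] $\chi(H)\leq\chi(G)$ and $\rho(G)/2\leq\rho(H)\leq2\rho(G)$,
\item[(c)] some independent set of $H$ has $\rho(H)m$ vertices in each $V_j$.
\end{enumerate}
\end{claim}

\begin{proof}
Color the vertices of $G$ independently and uniformly with $d$ colors. Delete each vertex that has a neighbor of its own color, or more than $c$ neighbors of one color, and let $G'$ be the remaining graph. A given vertex is deleted with probability at most $1/100+d\cdot100^{-c-1}\leq1/50$. By Markov's inequality, with probability at least $23/25$, at least half of $V(G)$ and at least half of a fixed maximum independent set survive. Let $H$ be the disjoint union of $d$ copies of $G'$, colored by the $d$ cyclic shifts of this coloring, and let $V_1,\dots,V_d$ be the color classes. Then (a) and (b) hold. Every vertex of $G'$ has exactly one copy in each class, which gives (c).
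\end{proof}

We work with the parameters
$$N=2cm,\qquad q=(c/N)^{d-1},\qquad \eta=N^{-3rd},\qquad s=\eta^{-6},\qquad k=\binom{r}{r/d}\leq(ed)^{r/d}.$$
For each unordered pair $ij$ of distinct elements of $[d]$, create a set $S_{ij}$ of $N$ \emph{slots}. Every edge between $V_i$ and $V_j$ gets one slot, which contains its two endpoints. Add slots containing a single vertex until every vertex of $V_i\cup V_j$ is in exactly $c$ slots of $S_{ij}$. This uses at most $N$ slots, and the others are left empty. Thus, a slot contains at most one vertex from each class, and two vertices in a common slot are adjacent.

Next, we define the grid. Let $Q$ be the set of proper prefixes, including the empty one, of the binary words of length $r$ with exactly $r/d$ zeros. Then $|Q|\leq rk$. For a binary word $u$, let $\val(u)$ be the number with binary expansion $0.u1$. Note that $\val(v)<\val(u)$ if $v$ starts with $u0$, and $\val(v)>\val(u)$ if $v$ starts with $u1$. Call the elements of $[d]\times Q$ \emph{digits}, and let
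$$\Omega=\{0,\dots,s-1\}^{[d]\times Q}.$$
We write $\mu$ for the uniform probability measure on $\Omega$, and $\E$ for the corresponding expectation. Identify $\omega\in\Omega$ with the point of $\mathbb{Z}^d$ whose $i$-th coordinate has base $s$ expansion $(\omega(i,u))_{u\in Q}$, listed by increasing $\val(u)$, starting with the most significant place.

For a word $\sigma$ over $[d]$ and $i\in[d]$, let $\sigma^i$ be the binary word obtained by replacing the letter $i$ with 0 and all other letters with 1. Call $\sigma\in[d]^r$ \emph{balanced} if every letter appears in it $r/d$ times. For balanced $\sigma$, let
$$D(\sigma)=\{(i,u)\in[d]\times Q:\val(u)<\val(\sigma^i)\}.$$
A \emph{$\sigma$-block} is a subset of $\Omega$ obtained by prescribing the values of the digits in $D(\sigma)$. The $\sigma$-blocks partition $\Omega$. In each coordinate we prescribe an initial segment of the digits, so a block is the set of integer points of a box, its convex hull. Two blocks intersect if and only if these boxes do, so we make no distinction between them.

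At least $d^r/(r+1)^d$ words are balanced, and $|D(\sigma)|$ takes at most $drk+1$ values. Let $T$ be a largest set of balanced words with the same value of $|D(\sigma)|$. Then all $\sigma$-blocks with $\sigma\in T$ have the same measure. As $k\leq1.1^r$ for $d\geq100$ and $r$ is large, we have
\begin{equation}\label{eq:T}
|T|\geq\frac{d^r}{(r+1)^d(drk+1)}\geq4\left(\frac d2\right)^r.
\end{equation}

Let $T_\ell$ be the set of prefixes of length $\ell$ of the words in $T$. For $\pi\in T_\ell$ with $\ell<r$ and $i\in[d]$, define the digit $x_i(\pi)=(i,\pi^i)$. The order of the digits was chosen so that
\begin{equation}\label{eq:digits}
\text{if $\sigma\in T$ starts with $\pi i$, then $x_i(\pi)\notin D(\sigma)$ and $x_j(\pi)\in D(\sigma)$ for every $j\neq i$.}
\end{equation}
For $\tau\in T_\ell$ with $\ell\leq r$, set
$$\Free(\tau)=\{x_i(\pi):\pi i\text{ is a prefix of }\tau\},\qquad \Fix(\tau)=\{x_j(\pi):\pi i\text{ is a prefix of }\tau,\ j\neq i\},$$
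where $\tau$ counts as a prefix of itself. These two sets are disjoint, and if $\ell<r$, they contain none of the digits $x_i(\tau)$. A subset of $\Omega$, or a function on $\Omega$, \emph{ignores} a digit if it is invariant under changing that digit. We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose that $R$ ignores the digit $x$, and $R'$ ignores a different digit $y$. If some $\omega\in R$ and $\omega'\in R'$ agree outside $\{x,y\}$, then $R\cap R'\neq\emptyset$.
\end{itemize}
Indeed, changing $\omega(x)$ to $\omega'(x)$ gives a common point.

Now we select the boxes. For $\pi\in T_\ell$ with $\ell<r$ and a pair $ij$, let
$$J(\pi,ij)=\Fix(\pi)\cup\{x_l(\pi):l\neq i,j\},$$
so $1\leq|J(\pi,ij)|\leq rd$. Let $h_{\pi,ij}:\Omega\to S_{ij}$ be chosen uniformly among the functions that depend only on the digits in $J(\pi,ij)$, independently for all $\pi$ and $ij$. Say that $a\in V_i$ is the \emph{$\pi i$-label} of $\omega$ if the slot $h_{\pi,ij}(\omega)$ contains $a$ for every $j\neq i$. A point has at most one $\pi i$-label. For $\tau\in T_\ell$, let $A(\tau)$ be the set of points that have a $\tau'$-label for every nonempty prefix $\tau'$ of $\tau$. Both $A(\tau)$ and these labels depend only on the digits in $\Fix(\tau)$.

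Let $\B_0$ be the family of all $\sigma$-blocks contained in $A(\sigma)$, over all $\sigma\in T$. By \eqref{eq:digits}, we have $\Fix(\sigma)\subset D(\sigma)$. Hence, $A(\sigma)$ is a union of $\sigma$-blocks, and each of them has a well-defined \emph{label sequence} $(a_1,\dots,a_r)\in V_{\sigma_1}\times\dots\times V_{\sigma_r}$.

\begin{lemma}\label{lemma:adjacent}
If two distinct members of $\B_0$ intersect, then for some $\ell$, their $\ell$-th labels are adjacent in $H$.
\end{lemma}

\begin{proof}
The two blocks belong to different words of $T$, which start with $\pi i$ and $\pi j$ for some $\pi$ and $i\neq j$. If $\omega$ is a common point, then the slot $h_{\pi,ij}(\omega)$ contains both the $\pi i$-label of the first block and the $\pi j$-label of the second.
\end{proof}

So independent sets of $H$ give disjoint subfamilies of $\B_0$. The main task is to show that there are no much larger ones, for which we need just one property of the random functions. Let $J$ be a nonempty set of digits. Call a function on $\Omega$ \emph{$J$-simple} if it is a product of functions $\Omega\to[0,1]$, each of which ignores some digit of $J$. Let $\W(J)$ be the convex hull of the $J$-simple functions.

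\begin{lemma}\label{lemma:random}
With probability at least $9/10$, for every function $h=h_{\pi,ij}$, every slot $v\in S_{ij}$ and all $W,W'\in\W(J(\pi,ij))$, we have
\begin{equation}\label{eq:random}
\left|\E\left[\left(\one_{h=v}-\frac1N\right)\max(W,W')\right]\right|\leq\eta.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\pi$ and $ij$, and write $J=J(\pi,ij)$. Fixing the digits outside $J$ turns a $J$-simple function into a $J$-simple function on $X=\{0,\dots,s-1\}^J$. So it is enough to prove \eqref{eq:random} for functions on $X$.

Call a function on $X$ \emph{basic} if it has the form $\prod_{x\in J}f_x$, where $f_x:X\to\{0,1\}$ ignores $x$. There are at most $2^{rd|X|/s}$ basic functions. Every $J$-simple function is the expectation of a random basic function: replace each factor $f$ by $\one_{f\geq z}$, with independent uniform thresholds $z\in(0,1]$. Hence, the same is true of every $W\in\W(J)$. The average of $t=4\eta^{-2}$ independent samples has variance at most $1/(4t)$ at each point. Therefore, some average $\widetilde W$ of $t$ basic functions satisfies $\E|W-\widetilde W|\leq\eta/4$.

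Consequently, it suffices to prove \eqref{eq:random} with $\eta/2$ in place of $\eta$ for pairs of such averages. The number of these pairs is at most $2^{2trd|X|/s}\leq e^{\eta^2|X|/4}$. For a fixed pair and a fixed slot, the failure probability is at most $2e^{-\eta^2|X|/2}$ by Hoeffding's inequality, as the values of $h$ on $X$ are independent. There are at most $d^{r+2}$ functions $h$, and $|X|\geq s$. So the total failure probability is at most $2Nd^{r+2}e^{-\eta^2s/4}\leq\eta^{-1}e^{-\eta^{-4}/4}<1/10$.
\end{proof}

From now on, assume that the conclusions of Claim \ref{claim:partite} and Lemma \ref{lemma:random} hold. We begin by counting the boxes.

\begin{claim}\label{claim:count}
Let $\sigma\in T$ and $\mathbf a\in V_{\sigma_1}\times\dots\times V_{\sigma_r}$. The $\sigma$-blocks in $\B_0$ with label sequence $\mathbf a$ have total measure between $q^r/2$ and $3q^r/2$.
\end{claim}

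\begin{proof}
The labels are determined by the $r(d-1)$ functions $h_{\pi,ij}$, where $\pi i$ is a prefix of $\sigma$ and $j\neq i$. Prescribe a slot for each of them, and impose these conditions one at a time, in increasing order of the length of $\pi$. When we reach $h_{\pi,ij}$, every earlier condition ignores a digit $x_l(\pi)$ with $l\neq i,j$. So the indicator $W$ of the earlier conditions is $J(\pi,ij)$-simple. By \eqref{eq:random} with $W'=W$, the new condition divides the measure by $N$, up to an additive error of $\eta$. The final measure thus differs from $N^{-r(d-1)}$ by at most $rd\eta\leq\frac12N^{-r(d-1)}$. Exactly $c^{r(d-1)}$ prescriptions give the label sequence $\mathbf a$.
\end{proof}

Set $\theta=3cq\cdot\alpha(H)$. We will show that each round shrinks the measure that a disjoint family can cover by a factor of about $\theta$. The next lemma is the reason for this, and it involves no geometry.

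\begin{lemma}\label{lemma:award}
For every pair $ij$, award each slot of $S_{ij}$ to either $i$ or $j$. For $a\in V_i$ and $j\neq i$, let $g_{a,j}$ be the proportion of the slots of $S_{ij}$ that contain $a$ and are awarded to $i$. Then
$$\sum_{i=1}^d\sum_{a\in V_i}\prod_{j\neq i}g_{a,j}\leq\theta.$$
\end{lemma}

\begin{proof}
Direct each edge of $H$ towards the class that was awarded its slot. Let $o(a)$ be the out-degree of $a$, and let $z=e^{-1/c}$. If $a$ has $p$ out-neighbors in $V_j$, then $g_{a,j}\leq(c-p)/N\leq(c/N)z^p$. So the term of $a$ is at most $qz^{o(a)}$. The vertices with $o(a)\leq t$ induce a $2t$-degenerate, hence $(2t+1)$-colorable graph, so their number is at most $(2t+1)\alpha(H)$. Therefore,
$$\sum_az^{o(a)}=(1-z)\sum_{t\geq0}z^t\,|\{a:o(a)\leq t\}|\leq\frac{1+z}{1-z}\,\alpha(H)\leq(2c+1)\alpha(H)\leq 3c\cdot\alpha(H),$$
as required.
\end{proof}

We can now analyze a single round.

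\begin{lemma}\label{lemma:round}
Let $\pi\in T_\ell$ with $\ell<r$, and let $U\subset\Omega$ be such that $\one_U$ is $J(\pi,ij)$-simple for every pair $ij$. Let $R_1,\dots,R_d$ be pairwise disjoint subsets of $U$ such that $R_i$ ignores $x_i(\pi)$, and every point of $R_i$ has a $\pi i$-label. Then
$$\sum_{i=1}^d\mu(R_i)\leq\theta\mu(U)+d^2N\eta.$$
\end{lemma}

\begin{proof}
We drop $\pi$ from the notation. By $(*)$, no point of $R_i$ agrees with a point of $R_j$ outside $\{x_i,x_j\}$. Hence, there is a function $F_{ij}:\Omega\to\{i,j\}$ that ignores $x_i$ and $x_j$, equals $i$ on $R_i$, and equals $j$ on $R_j$. For $a\in V_i$ and $j\neq i$, let $f_{a,j}$ be the indicator of the event that the slot $h_{ij}$ contains $a$ and $F_{ij}=i$. Then
$$\sum_{i=1}^d\mu(R_i)\leq\Phi:=\E\Bigg[\one_U\sum_{i=1}^d\sum_{a\in V_i}\prod_{j\neq i}f_{a,j}\Bigg].$$
We go through the pairs $ij$ one by one, and redefine the functions $f_{a,j}$ for $a\in V_i$ and $f_{a,i}$ for $a\in V_j$. Throughout, for every $i$, every $a\in V_i$ and every $j\neq i$, the function $f_{a,j}$ takes values in $[0,1]$ and ignores $x_i$ and $x_j$.

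Consider the step of the pair $ij$. For $a\in V_i\cup V_j$, let $W_a$ be the average of $\one_U\prod_{l\neq i,j}f_{a,l}$ over the values of $x_i$ and $x_j$. The factor $f_{a,l}$ ignores $x_l\in J(ij)$, so $W_a\in\W(J(ij))$. For a slot $v\in S_{ij}$, let $W_{v,i}=W_a$ if $v$ contains a vertex $a\in V_i$, and let $W_{v,i}=0$ otherwise. Define $W_{v,j}$ in the same way. As $h_{ij}$ and $F_{ij}$ ignore $x_i$ and $x_j$, the contribution of the vertices of $V_i\cup V_j$ to $\Phi$ is
\begin{align*}
\sum_{v\in S_{ij}}\E\left[\one_{h_{ij}=v}\left(\one_{F_{ij}=i}W_{v,i}+\one_{F_{ij}=j}W_{v,j}\right)\right]&\leq\sum_{v\in S_{ij}}\E\left[\one_{h_{ij}=v}\max(W_{v,i},W_{v,j})\right]\\
&\leq\frac1N\sum_{v\in S_{ij}}\E\left[\max(W_{v,i},W_{v,j})\right]+N\eta,
\end{align*}
where we used \eqref{eq:random}. At each point $\omega$, award every slot $v\in S_{ij}$ to $i$ if $W_{v,i}(\omega)\geq W_{v,j}(\omega)$, and to $j$ otherwise. Let the new values $f_{a,j}(\omega)$ and $f_{a,i}(\omega)$ be the corresponding proportions $g_{a,j}$ and $g_{a,i}$ from Lemma \ref{lemma:award}. These functions ignore $x_i$ and $x_j$, and the new contribution of $V_i\cup V_j$ is exactly $\frac1N\sum_v\E[\max(W_{v,i},W_{v,j})]$. The other terms do not change, so $\Phi$ decreases by at most $N\eta$.

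After the last step, all slots are awarded at every point. Applying Lemma \ref{lemma:award} pointwise, the final value of $\Phi$ is at most $\theta\mu(U)$.
\end{proof}

To iterate this bound, we enclose the sets used in one round in suitable sets $U$, and check that these enclosures are still disjoint.

\begin{lemma}\label{lemma:measure}
Every subfamily of pairwise disjoint members of $\B_0$ has total measure at most $2\theta^r$.
\end{lemma}

\begin{proof}
An \emph{$\ell$-packing} is a system of pairwise disjoint sets $(R_\tau)_{\tau\in T_\ell}$ such that $R_\tau\subset A(\tau)$ and $R_\tau$ ignores every digit of $\Free(\tau)$. Let $w_\ell$ be the maximum total measure of an $\ell$-packing, so $w_0=1$. A disjoint subfamily of $\B_0$ gives an $r$-packing, in which $R_\sigma$ is the union of its $\sigma$-blocks, because $\Free(\sigma)\cap D(\sigma)=\emptyset$ by \eqref{eq:digits}. It remains to bound $w_r$.

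Let $(R_\tau)$ be an $\ell$-packing with $\ell\geq1$. For $\pi\in T_{\ell-1}$, let $R_\pi=\bigcup_iR_{\pi i}$, where $R_{\pi i}=\emptyset$ if $\pi i\notin T_\ell$. The sets $R_\pi$ are pairwise disjoint, and $R_\pi$ ignores the digits of $\Free(\pi)$. For a digit $x$, let $R_\pi^x$ be the set of points that agree with some point of $R_\pi$ outside $x$, and define
$$U_\pi=A(\pi)\cap\bigcap_{x\in\Fix(\pi)}R_\pi^x.$$
Then $R_\pi\subset U_\pi$. The set $R_\pi^x$ ignores $x$, and $A(\pi)$ ignores every $x_l(\pi)$. So the indicator of $U_\pi$ is $J(\pi,ij)$-simple for every pair $ij$, and Lemma \ref{lemma:round} gives
\begin{equation}\label{eq:step}
\mu(R_\pi)\leq\theta\mu(U_\pi)+d^2N\eta.
\end{equation}

We claim that $(U_\pi)$ is an $(\ell-1)$-packing. Each set in the definition of $U_\pi$ ignores the digits of $\Free(\pi)$, so only disjointness has to be checked. Let $\pi\neq\pi'$ start with $\xi i$ and $\xi j$, where $i\neq j$, and suppose that $\omega\in U_\pi\cap U_{\pi'}$. As $x_j(\xi)\in\Fix(\pi)$, the point $\omega$ agrees with a point of $R_\pi$ outside $x_j(\xi)$. Likewise, it agrees with a point of $R_{\pi'}$ outside $x_i(\xi)$. But $R_\pi$ ignores $x_i(\xi)$ and $R_{\pi'}$ ignores $x_j(\xi)$, so these two sets intersect by $(*)$, a contradiction.

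Summing \eqref{eq:step} over $\pi$, we get $w_\ell\leq\theta w_{\ell-1}+d^{r+1}N\eta$. Since $\theta\geq q\geq N^{-d}$ and $rd^{r+1}N\leq N^{2rd}$, it follows that
$$w_r\leq\theta^r\left(1+rN^{rd}\cdot d^{r+1}N\eta\right)\leq2\theta^r,$$
which is the desired bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conclusions of Claim \ref{claim:partite} and Lemma \ref{lemma:random} hold together with probability at least $4/5$. Assume that they do. We first verify (2) and (3) for $\B_0$.

All members of $\B_0$ have the same measure, so we can count them by adding up their measures. By Claim \ref{claim:count}, the sum over all of $\B_0$ is between $\frac12|T|(mq)^r$ and $\frac32|T|(mq)^r$. Hence, Lemma \ref{lemma:measure} and \eqref{eq:T} give
$$\rho(\B_0)\leq\frac{4\theta^r}{|T|(mq)^r}=\frac{4(3cd\rho(H))^r}{|T|}\leq(6c\rho(H))^r\leq(15\rho(G)\log d)^r.$$
Next, consider the boxes all of whose labels lie in the independent set from Claim \ref{claim:partite}(c). They are pairwise disjoint by Lemma \ref{lemma:adjacent}, and their total measure is at least $\frac12|T|(\rho(H)mq)^r$. Therefore,
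$$\rho(\B_0)\geq\rho(H)^r/3\geq(\rho(G)/3)^r.$$
For (3), fix a proper coloring of $H$ with at most $\chi(G)$ colors, and color each box with the sequence of the colors of its labels. This is a proper coloring by Lemma \ref{lemma:adjacent}.

It remains to arrange (1). Let $Z=(6d)^{r/d}$, which is an integer of size $(\log M)^{O(1)}$. We have $|\B_0|\leq d^r|\Omega|$. Using $\log M\leq2^{r/d}$ and $2e<6$, we get for large $M$ that
$$\log(d^r|\Omega|)\leq r\log d+drk\cdot18rd\log N=O\left(r^2(2ed)^{r/d}\right)\leq Z.$$
Let $\B$ consist of $\lfloor2^Z/|\B_0|\rfloor$ translates of $\B_0$, placed far apart. This changes neither $\rho$ nor $\chi$, and $n=|\B|$ satisfies $Z-1\leq\log n\leq Z$, which implies (1). The random functions and the boxes can all be listed in time $2^{O(Z)}$, which is quasi-polynomial in $M$.
\end{proof}

\section{Upper bounds}\label{section:upper}

For comparison with our lower bounds, we include the standard divide-and-conquer algorithm.

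\begin{theorem}\label{thm:upper}
Let $d\geq2$. For a family $\B$ of $n$ boxes in $\mathbb{R}^d$, one can approximate $\alpha(\B)$ within a factor of $O((\log n)^{d-2})$, and $\chi(\B)$ within a factor of $O((\log n)^{d-1})$, in polynomial time.
\end{theorem}

\begin{proof}
Choose a hyperplane orthogonal to the last axis with at most $n/2$ boxes strictly on either side. Remove the boxes that meet it, and continue recursively on the two sides. Grouping the boxes by the depth at which they are removed splits $\B$ into at most $1+\log n$ subfamilies. Within a subfamily, boxes removed by different hyperplanes are disjoint, while boxes removed by the same hyperplane intersect if and only if their projections to $\mathbb{R}^{d-1}$ do. After translating the projections of the different groups apart, each subfamily becomes a family in $\mathbb{R}^{d-1}$ with the same intersection graph.

Repeating this $d-2$ times leaves at most $(1+\log n)^{d-2}$ planar families. Run Mitchell's constant factor algorithm \cite{M21} on each, and return the largest disjoint subfamily found. Repeating it $d-1$ times leaves at most $(1+\log n)^{d-1}$ families of intervals. Color each of them optimally, with its own set of at most $\chi(\B)$ colors.
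\end{proof}

\section{Concluding remarks}

Theorems \ref{thm:independence}, \ref{thm:coloring} and \ref{thm:upper} determine the leading term of the optimal exponent. They do not give its exact value, and our lower bounds say nothing about small dimensions. The construction itself cannot reach the exponent $d-2$. The blocks of one word are pairwise disjoint, so the gap it creates is at most $|T|\leq d^r$, while $k^d$ is roughly $(ed)^r$. This forces a loss of order $d/\log d$ in the exponent. It would be interesting to know whether such a loss is real, that is, whether the number of logarithmic factors that a polynomial time algorithm can save tends to infinity with $d$.

\end{document}
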